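# The cone of discriminants of stable bundles on an abelian fourfold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Muñoz strengthened the Bogomolov inequality on abelian fourfolds and asked whether his inequality is also sufficient for the existence of polystable bundles. For every polarized complex abelian fourfold, we determine the closed cone generated by the discriminants of stable bundles. This gives the complete list of linear inequalities of Bogomolov type. We also compute the pseudoeffective cone of surfaces on a general fourfold of Weil type, and we disprove the algebraic form of a conjecture of Pavel, Ross and Toma.

## 1. Introduction

Let $X$ be a complex abelian fourfold with a rational ample class $\omega$. Let $N^p\subset H^{2p}(X,\mathbb R)$ be the real span of the Hodge classes. Stability always means slope stability. For a torsion-free sheaf $E$ of rank $r$, put
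$$\beta(E)=c_2(E)-\tfrac{r-1}{2r}c_1(E)^2=\tfrac1{2r}c_1(E)^2-\mathrm{ch}_2(E)\in N^2 .$$

### Previous results

Write $\beta(E)=\beta_0+\beta_1\omega+k\omega^2$ with $\beta_0,\beta_1$ primitive. For polystable bundles, Bogomolov's inequality says $k\ge0$. Muñoz [Mu] proved
$$k\ge k_m(\beta_0)=\tfrac14\max\{\beta_0\,c\,\bar c/\mathrm{vol}\;:\;c\in H^{2,0},\ |c|=1\},$$
and asked whether this condition is sufficient.

Chen–Wentworth [CW] and Pavel–Ross–Toma [PRT] obtained more general inequalities from Hodge–Riemann pairs. In particular, on a complex torus, every pair that is Hodge–Riemann on $H^{1,1}$ gives a Bogomolov inequality [PRT, Cor. 4.17]. Muñoz's inequality, and all the inequalities given by such pairs $(\omega^3,\Omega)$, follow from the Chern–Weil condition
$$\beta(E)\in\mathcal C_\omega:=\Big\{-\sum\alpha_i^2\;:\;\alpha_i\in H^{1,1}(X,\mathbb R),\ \alpha_i\omega^3=0\Big\}.$$

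On the existence side, Mistretta [Mi] realizes algebraic classes up to an uncontrolled multiple of $\omega^2$. Markman proved the Hodge conjecture for abelian fourfolds [M2, Cor. 1.6.1]. He had earlier treated Weil fourfolds of discriminant 1 using hyperholomorphic sheaves and Cayley classes [M1]. These results do not determine the cone generated by the classes $\beta(E)$.

### The main theorem

A *Weil field* is an imaginary quadratic field $K\subset\mathrm{End}^0(X)$ acting on $H^{1,0}$ with multiplicities $(2,2)$. An ample class $\eta\in N^1$ is *compatible* with $K$ if $\lambda^*\eta=|\lambda|^2\eta$ for all $\lambda\in K$. Given such a pair, choose a basis $v_1,\dots,v_4$ of $H^{1,0}$ such that
$$\eta=\sum\theta_k,\qquad \theta_k=\tfrac i2v_k\bar v_k,$$
and such that $\lambda\in K$ acts by $(\lambda,\lambda,\bar\lambda,\bar\lambda)$. Put
$$w=\tfrac14v_1v_2\bar v_3\bar v_4,\qquad \zeta_\eta(x)=\tfrac12\eta^2+xw+\bar x\bar w\in N^2\quad(x\in\mathbb C).$$
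The class $w$ is well defined up to a phase. The classes $xw+\bar x\bar w$ form the plane $W_K$ of real Weil classes.

Let $\mathcal G_\omega\subset N^2$ be the closed convex cone generated by the following classes.

* **(G1)** $-\alpha^2$, where $\alpha\in N^1$ and $\alpha\omega^3=0$.
* **(G2)** $A^2$, where $A\in N^1$ is nef.
* **(G3)** $\zeta_\eta(x)$ with $|x|=2$. Here $K$ is a Weil field, and $\eta$ is a compatible rational ample class whose eigenvalues $t_1,\dots,t_4$ relative to $\omega$ satisfy
$$t_k<\tfrac12(t_1+t_2+t_3+t_4)\quad\text{for all }k.\tag{1}$$

**Theorem 1.** *Let $(X,\omega)$ be any polarized complex abelian fourfold.*

*(a) Every $\omega$-semistable torsion-free sheaf $E$ has $\beta(E)\in\mathcal G_\omega$.*

*(b) The positive multiples of the classes $\beta(E)$ of $\omega$-stable vector bundles are dense in $\mathcal G_\omega$. Every rational class in the interior of $\mathcal G_\omega$ has a positive multiple equal to $c_2(E)$ for a polystable vector bundle $E$ with trivial determinant.*

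So no further homogeneous linear inequality holds for $\beta(E)$. We do not decide which boundary classes are attained, or which multiples and ranks are needed.

**Corollary 2.**

*(i) Suppose $\mathrm{End}^0(X)$ is a Weil field, with arbitrary discriminant. Then $\zeta_\omega(x)$ is pseudoeffective iff $|x|\le1$, lies in $\mathcal G_\omega$ iff $|x|\le2$, and is nef iff $|x|\le3$. In particular, Muñoz's inequality is asymptotically sharp on $X$.*

*(ii) The conjecture of [PRT, §1] that every Hodge–Riemann pair is a Bogomolov pair is false in its algebraic form, where the Hodge–Riemann condition is imposed on $N^1$.*

*(iii) Suppose $X$ has Picard number 4 and $N^2\neq(N^1)^2$. In an $\omega$-orthonormal eigenbasis for $\mathrm{End}^0(X)$, ordered as above, the elements of $N^2$ are the classes $\sum_{i<j}b_{ij}\theta_i\theta_j+xw+\bar x\bar w$. Such a class lies in $\mathcal G_\omega$ if and only if*
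$$\sum_{i<j}b_{ij}d_{ij}^2\ \ge\ |x|\,(d_{12}d_{34}+d_{13}d_{24}+d_{14}d_{23})$$
*whenever the $d_{ij}$ are the mutual distances of four points in $\mathbb R^3$.*

*(iv) Suppose $\mathrm{End}^0(X)$ is a definite quaternion algebra over $\mathbb Q$. Then some rational Hodge classes in the interior of $\mathcal C_\omega$ have no positive multiple equal to $\beta(E)$ with $E$ semistable. So Muñoz's condition is not sufficient in general, even asymptotically.*

Sections 3–5 construct the bundles. The main step is a cubic operation on surfaces that amplifies any nonzero Weil component to the largest possible one. Sections 6–7 prove the inequalities, and Section 8 proves the corollary.

## 2. Conventions

We identify cohomology classes with translation-invariant forms. Put $U=H^{1,0}(X)$ and $\theta_v=\frac i2v\bar v$ for $v\in U$.

Given a basis of $U$, we identify real $(1,1)$-classes with Hermitian matrices by $\theta_v\leftrightarrow vv^*$. We identify real $(2,2)$-classes with Hermitian matrices $(\gamma_{ij,kl})$ on $\bigwedge^2U$ by $\frac14\xi\bar\xi\leftrightarrow\xi\xi^*$. Products of classes always mean wedge products. Thus $\alpha^2/2$ is the matrix of $2\times2$ minors of $\alpha$. A class in $N^1$ is nef iff its matrix is positive semidefinite. The class of a surface is an average of classes $\theta_u\theta_v$, so it is positive semidefinite.

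For a Kähler class $\kappa$, put $\mathrm{tr}_\kappa\alpha=4\alpha\kappa^3/\kappa^4$. The forms $\mathrm{tr}_\kappa$ are exactly the linear forms $\ell$ with $\ell(\theta_v)>0$ for all $v\ne0$. We call such forms *positive*. Each defines a slope $\ell(c_1)/\mathrm{rk}$, which depends only on $\ell|_{N^1}$.

In Sections 4–5, degrees and slopes refer to $\mathrm{tr}_\omega$. After rescaling, we assume $\omega=c_1(H)$ with $H$ symmetric and very ample.

If $E$ is an extension of torsion-free sheaves $E_1,E_2$ of ranks $r_1,r_2$, then
$$\beta(E)=\beta(E_1)+\beta(E_2)-\frac{r_1r_2}{2(r_1+r_2)}\Big(\frac{c_1(E_1)}{r_1}-\frac{c_1(E_2)}{r_2}\Big)^2.\tag{2}$$

## 3. Extremal surfaces in Weil fourfolds

Let $\mathcal I\subset N^2$ be the closure of the set of classes $c[Z]$, where $c\ge0$ and $Z\subset X$ is an *irreducible* surface.

**Proposition 3.** *Let $K$ be a Weil field and $\eta$ a compatible rational ample class. Then $\zeta_\eta(x)\in\mathcal I$ whenever $|x|=1$.*

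The idea of combining several imperfect copies of an object into a better one is borrowed from state distillation [BK].

*Proof.* Write $\zeta=\zeta_\eta$. The matrix $\zeta(x)$ has the eigenvalue $1-|x|$, so $\zeta(x)\in\mathcal I$ forces $|x|\le1$.

We use the following fact twice. In a proper family of subvarieties with irreducible total space, all components of a general member have the same class. Indeed, take the Stein factorization of a resolution of the total space. The components are then birational images of general fibres over one irreducible base.

*Step 1: $\zeta(x)\in\mathcal I$ for some $x\neq0$.* By [M2], some element of $K^0(X)$ has $\mathrm{ch}_0=\mathrm{ch}_1=0$ and $0\ne\mathrm{ch}_2\in W_K$. Let $L$ be an ample line bundle with class in $\mathbb Q\eta$. Every element of $K^0(X)$ can be written as $[F]-m[L^{-n}]$ with $F$ a vector bundle. After twisting by a power of $L$, we obtain a globally generated bundle $F$ with
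$$c_2(F)\in\mathbb Q\eta^2+(W_K\setminus0).$$

This class is represented by the locus where $\mathrm{rk}F-1$ general sections are dependent. The total space of these loci is a fibre bundle over $X$ with irreducible fibres. Hence $c_2(F)\in\mathcal I$. Its $\eta^2$-coefficient is positive, since it is positive semidefinite and nonzero.

*Step 2: rotation.* For $0\neq\lambda\in K\cap\mathrm{End}(X)$, the components of $\lambda^{-1}Z$ are translates of each other. So $\lambda^*$ preserves $\mathcal I$. Also $\lambda^*\zeta(x)=|\lambda|^4\zeta(x\lambda^4/|\lambda|^4)$. These phases are dense in the circle, so the condition $\zeta(x)\in\mathcal I$ depends only on $|x|$.

*Step 3: a cubic operation.* For $\lambda_0,\lambda_1,\lambda_2\in K\cap\mathrm{End}(X)$, define $f_j,p:X\times X\to X$ by $f_j(s,t)=s+\lambda_jt$ and $p(s,t)=s$. Put
$$T(\gamma)=p_*(f_0^*\gamma\cdot f_1^*\gamma\cdot f_2^*\gamma).$$

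Let $Z$ be an irreducible surface. By Kleiman transversality, $\prod f_j^*[Z]$ is represented by $\bigcap f_j^{-1}(Z+y_j)$ for general $y_0,y_1,y_2\in X$. The total space of this family is isomorphic to $X^2\times Z^3$, which is irreducible. Therefore $T(\mathcal I)\subset\mathcal I$.

The map $T$ is a homogeneous polynomial in the $\lambda_j,\bar\lambda_j$. By scaling and continuity, $T(\mathcal I)\subset\mathcal I$ for all $\lambda_j\in K\otimes\mathbb R=\mathbb C$. We take $\lambda_j=\rho^j$, where $\rho=e^{2\pi i/3}$.

*Step 4: computation of $T$.* Put $h=\eta^2/2$ and $(u_1,\dots,u_4)=(v_1,v_2,\bar v_3,\bar v_4)$. Then
$$w=\tfrac14u_1u_2u_3u_4,\qquad\eta=\tfrac i2\sum\epsilon_mu_m\bar u_m,\qquad \eta^4=24w\bar w,$$
where $\epsilon=(1,1,-1,-1)$. Primes denote forms on the second factor, so $f_j^*u=u+\rho^ju'$. Write $h_j,w_j,\eta_j$ for the pullbacks by $f_j$. Rescale $p_*$ so that $p_*(w'\bar w')=1$.

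Let $e_1,e_2$ be the elementary symmetric functions of variables $\tau_0,\tau_1,\tau_2$. The form $\sum\tau_j\eta_j$ is a sum of four $2\times2$ Hermitian blocks. Each block has fibre entry $e_1$ and determinant $3e_2$. Hence
$$p_*\exp\Big(\sum\tau_j\eta_j\Big)=\prod_m(e_1+3e_2\theta_m).$$
The coefficient of $\tau_0^2\tau_1^2\tau_2^2$ in $e_1^2e_2^2$ is 15. So $p_*(h_0h_1h_2)=135h$.

In a product containing $w_j$, we may substitute $u'=-\rho^{-j}u$ in the other factors. After that, only the term $\rho^jw'$ of $w_j$ contributes to $p_*$. The conjugate rule holds for $\bar w_j$. Note also that $(1-\rho^m)^2=-3\rho^m$ when $3\nmid m$. For $\{j,k,l\}=\{0,1,2\}$ we obtain
$$\begin{aligned}
p_*(w_j\bar w_kh_l)&=\rho^{j-k}(1-\rho^{l-j})^2(1-\rho^{k-l})^2h=9h,\\
p_*(w_j\bar w_kw_l)&=\rho^{j-k}(1-\rho^{l-j})^4w=9w,\\
p_*(w_jh_kh_l)&=\tfrac{24}{4}\rho^{j-2k-2l}(1-\rho^{k-j})^2(1-\rho^{l-j})^2w=54w .
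\end{aligned}$$
The last line uses $(\frac i2\sum\epsilon_mu_m\bar u'_m)^4=24w\bar w'$. The products $w_jw_kh_l$ and $w_0w_1w_2$ vanish, because they have degree greater than 8 in the eight forms $u_m,u_m'$.

Adding all these terms and their conjugates gives, for real $x$,
$$T(\zeta(x))=27(5+2x^2)\;\zeta\Big(\frac{x(6+x^2)}{5+2x^2}\Big).$$

Now let $x$ be the largest real number with $\zeta(x)\in\mathcal I$. By Steps 1 and 2, $0<x\le1$. Since
$$\frac{x(6+x^2)}{5+2x^2}-x=\frac{x(1-x^2)}{5+2x^2},$$
maximality forces $x=1$. ∎

## 4. Making bundles stable

**Lemma 4.** *For each $a\ge0$ there is a constant $c$ such that $h^0(F)\le c\,\mathrm{rk}F$ for all torsion-free $F$ with $\mu_{\max}(F)\le a$.*

*Proof.* For sheaves of rank $r$, the Le Potier–Simpson estimate [HL, §3.3] gives
$$h^0(F)\le c_0\,r\,[\mu_{\max}(F)+C_r]_+^4,$$
where $c_0$ is independent of $r$. Apply it to $[m]^*(F\otimes H)$, whose maximal slope is at most $m^2(a+4)$. Every $H\otimes P$ with $P\in\mathrm{Pic}^0(X)$ has a nonzero section. Therefore
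$$h^0([m]^*(F\otimes H))=\sum_{P\in\mathrm{Pic}^0(X)[m]}h^0(F\otimes H\otimes P)\ge m^8h^0(F).$$
Divide by $m^8$ and let $m\to\infty$. ∎

The next lemma is a version of Maruyama's construction by elementary transformations [Ma], with control that is uniform in the rank.

**Lemma 5.** *Let $A$ be a very ample line bundle. There is a constant $c_A$ with the following property. Suppose that*

* *$G$ is a vector bundle of rank $r\ge4$ with $\mu_{\max}(G)\le0$;*
* *$B_0$ is a line bundle with $G\otimes B_0$ globally generated, and $B=B_0\otimes A^d$ with $d^3\ge c_Ar$;*
* *$k$ is an integer with $\deg G+k\deg A>0$.*

*Then there is a stable vector bundle $G'$ with $\mathrm{ch}\,G'=\mathrm{ch}\,G+k(e^{A-B}-e^{-B})$.*

*Proof.* Let $c$ be the constant of Lemma 4 for $a=\deg A$, and put $c_A=6c$. Choose smooth irreducible divisors $D_i=\{f_i=0\}\in|A|$, for $1\le i\le k$, with simple normal crossings. For $s_i\in H^0(G\otimes B)$, define $G'$ by
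$$0\to(B^{-1})^{\oplus k}\xrightarrow{((s_i),\ \mathrm{diag}(f_i))}G\oplus(A\otimes B^{-1})^{\oplus k}\to G'\to0 .$$

This sheaf is locally free if, at each point, the sections $s_i$ for which $D_i$ contains the point are independent. On an intersection of $j$ divisors, dependence is a condition of codimension $r-j+1>4-j$. So $G'$ is locally free for general $s_i$.

We have $G'/G=\bigoplus_i(A\otimes B^{-1})|_{D_i}$. Let $G_i\subset G'$ be the kernel of the map to the $i$-th summand. It is obtained by omitting the index $i$ from the construction, so it does not depend on $s_i$. It agrees with $G$ at the generic point $\xi_i$ of $D_i$.

Suppose $G'$ is not stable. Then it has a saturated subsheaf $F'$ of rank $0<r'<r$ such that
$$\mu_{\min}(F')\ge\mu_{\max}(G'/F')\quad\text{and}\quad\mu(F')\ge\mu(G')>0 .$$
Indeed, take the maximal destabilizing subsheaf, or a saturated subsheaf of equal slope if $G'$ is semistable. Since $\mu_{\max}(G)\le0$, we have $F'\not\subset G_i$ for some $i$. Put $F=F'\cap G_i$. The quotient $G_i/F\subset G'/F'$ is torsion-free, and $F$ has two further properties.

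1. *We have $\dim\mathrm{Hom}(F,G_i/F)\le cr'(r-r')$.* Since $F'(-D_i)\subset F$, this space embeds in $H^0(\mathcal Hom(F',G'/F')\otimes A)$. The tensor product theorem [HL, Thm. 3.1.4] gives $\mu_{\max}\mathcal Hom(F',G'/F')\le0$. So Lemma 4 applies.

2. *The section $s_i$ vanishes in the fibre of $(G_i/F)\otimes B$ at $\xi_i$.* Locally at $\xi_i$ we have $G'=G+\mathcal O\cdot s_i/f_i$, and $F'$ contains an element $g+s_i/f_i$ with $g\in G$. Hence $f_ig+s_i\in F$.

Fix the $s_j$ with $j\neq i$. By the tangent space bound for Quot schemes, the saturated rank $r'$ subsheaves $F\subset G_i$ satisfying property 1 form countably many families of dimension at most $cr'(r-r')$.

For each such $F$, property 2 imposes at least $(r-r')\binom{d+3}3$ linear conditions on $s_i$. To see this, choose $r-r'$ sections of $G\otimes B_0$ that give a basis of the fibre of the quotient at $\xi_i$. Multiply them by the degree $d$ monomials in four sections of $A$ that are algebraically independent on $D_i$. The products have linearly independent images.

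Since $\binom{d+3}3>cr$, the bad sections $s_i$ form a set of measure zero. Using relative Quot schemes, the bad tuples $(s_1,\dots,s_k)$ lie in a countable union of constructible sets, each of measure zero by Fubini's theorem. So a very general tuple gives a stable bundle $G'$. ∎

Call $\gamma\in N^2$ *approximable* if there is an integer $C>0$ with the following property. For every $\varepsilon>0$ there are vector bundles $G_n$, indexed by all sufficiently divisible squares $n$, of ranks $r_n\sim Rn^2$ for some $R>0$, such that

* $\mu_{\max}(G_n)\le0$ and $G_n\otimes H^{Cn}$ is globally generated;
* $\|c_1(G_n)\|\le\varepsilon nr_n$ and $\|\gamma+\mathrm{ch}_2(G_n)/(n^2r_n)\|\le\varepsilon$.

**Lemma 6.** *The approximable classes form a convex set. Each of them is a limit of positive multiples of classes $\beta(G')$ with $G'$ a stable vector bundle.*

*Proof.* Convexity follows by taking direct sums with suitable fixed multiplicities.

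For the second assertion, apply Lemma 5 to $G_n$ with
$$A=H,\qquad B_0=H^{Cn},\qquad d=n,\qquad k=1+\lfloor-\tfrac14\deg G_n\rfloor .$$
The hypothesis $n^3\ge c_Hr_n$ holds for large $n$. Also $k=O(\varepsilon nr_n)$. Hence $c_1(G')=O(\varepsilon nr_n)$ and $\mathrm{ch}_2(G')-\mathrm{ch}_2(G_n)=O(\varepsilon n^2r_n)$. The implied constants depend only on $X,\omega,C$. Therefore $\beta(G')/(n^2r_n)=\gamma+O(\varepsilon)$. ∎

## 5. Existence of stable bundles

### The classes (G1) and (G2)

If $E$ is a semistable bundle with $c_1(E)=0$, then $\beta(E)/\mathrm{rk}E$ is approximable. Indeed, for $n=m^2$ take $G_n=([m]^*E)^{\oplus n^2}$.

Taking $E=L\oplus L^{-1}$ with $\deg L=0$ gives a positive multiple of each class (G1) with $\alpha$ rational.

For $A$ very ample, apply Lemma 5 with $G=\mathcal O^{\oplus4}$, $B_0=\mathcal O$ and $k=1$. It gives a stable bundle $G'$ with $\beta(G')=(d-\frac38)A^2$. Taking $E=\mathcal End\,G'$ shows that a positive multiple of $A^2$ is approximable.

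### The classes (G3)

We use the following consequence of Berndtsson's curvature formula [Be, Thm. 1.2]. Let $S$ be a compact Kähler manifold. Let $\mathcal L$ be a Hermitian line bundle on $S\times\text{(disc)}$ with local weight $\phi$, positively curved on the fibres. Then the $L^2$ metric on the direct image of $K_S\otimes\mathcal L$ satisfies
$$\langle\Theta_{t\bar t}\,\sigma,\sigma\rangle\ge\int_S\big(\phi_{t\bar t}-|\bar\partial_S\phi_t|^2\big)|\sigma|^2e^{-\phi}.\tag{3}$$
Here the norm of $\bar\partial_S\phi_t$ is taken with respect to the fibrewise curvature form.

**Proposition 7.** *If $\eta$ is as in (G3) and $|u|=1$, then $\frac1{12}\zeta_\eta(2u)$ is approximable.*

*Proof.* Let $L$ be an ample $\mathbb Q$-line bundle of class $\eta$. By Proposition 3, there is an irreducible surface $Z$ whose ray is as close as we wish to that of $\zeta_\eta(-u)$. Let $f:S\to Z\subset X$ be a resolution, and let $\kappa$ be a Kähler form on $S$ with rational class. For a small rational $\delta>0$, let $M$ be an ample $\mathbb Q$-line bundle of class $f^*\eta+\delta\kappa$.

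Let $\mathcal P$ be the pullback to $S\times X$ of $(p_1+p_2)^*L\otimes p_1^*L^{-1}\otimes p_2^*L^{-1}$. Let $q:S\times X\to X$ be the projection. For sufficiently divisible $n$, put
$$E_n=q_*(K_S\otimes M^n\otimes\mathcal P^n).$$
By Kodaira vanishing, this is a vector bundle of rank $r_n\sim n^2M^2/2$.

*Chern classes.* By Grothendieck–Riemann–Roch, the limits
$$a_i=\lim_n\mathrm{ch}_i(E_n)/(n^ir_n)$$
are the components of $q_*e^{M+\mathcal P}/(M^2/2)$. They are continuous in $\delta$, and we compute them at $\delta=0$.

At a smooth point of $Z$, choose $\eta$-unitary coordinates whose first two directions span the tangent plane $T$. The integrand of $q_*e^{f^*\eta+\mathcal P}$ is then $(1-\theta_1)(1-\theta_2)$ times the volume form of $Z$. Put $\eta_T=\theta_1+\theta_2$. Thus $a_1$ and $a_2$ are the averages over $Z$ of $-\eta_T$ and $\eta_T^2/2$.

It follows that $a_2$ is the multiple of the Hodge star $*[Z]$ with trace 1, and that $a_1=-\Lambda_\eta a_2$. The class $\zeta_\eta(-u)$ is self-dual with trace 6, and $w$ is primitive. So for suitable $Z$ and $\delta$, the classes $a_1$ and $a_2$ are arbitrarily close to
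$$-\tfrac12\eta\qquad\text{and}\qquad\tfrac16\zeta_\eta(-u).\tag{4}$$

*Slopes.* Now choose a constant basis with $\eta=\sum\theta_k$ and $\omega=\sum\theta_k/t_k$. Put
$$\chi=\sum t_k\theta_k,\qquad\chi_\delta=f^*\chi+\delta^2\kappa,\qquad c=\frac{2M\cdot\chi_\delta}{M^2}.$$
Since $\eta w=0$, the number $c$ is arbitrarily close to $2\chi\eta^3/\eta^4=\frac12\sum t_k$. By (1), we may therefore assume $c\eta-\chi>0$ and $c>\delta$. Then
$$cM-\chi_\delta=f^*(c\eta-\chi)+(c\delta-\delta^2)\kappa$$
is a Kähler class, and it has the same square as $\chi_\delta$.

By Yau's theorem [Y], this class contains a Kähler form $\Xi$ with $\Xi^2=\chi_\delta^2$ pointwise. The Kähler form $\Omega=(\Xi+\chi_\delta)/c$ represents $M$ and satisfies $\mathrm{tr}_\Omega\chi_\delta=c$. This is Chen's solution of the $J$-equation on surfaces [Ch].

Give $M$ a metric with curvature $\Omega$, and give $\mathcal P$ the metric with invariant curvature. In the $k$-th coordinate direction, the function in parentheses in (3) is $-n\,\mathrm{tr}_\Omega f^*\theta_k$. Multiply by $t_k$ and sum over $k$. With curvatures normalized to represent $c_1$, we get
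$$\mathrm{tr}_\omega\Theta(E_n)\ge-n\sup_S\mathrm{tr}_\Omega f^*\chi\ge-nc .$$
The Chern–Weil formula for subsheaves then gives $\mu_{\max}(E_n^\vee)\le nc$.

*Conclusion.* Choose a rational number $b\ge c/\sum t_k$ close to $\frac12$, and put $G_n=E_n^\vee\otimes L^{-bn}$. Since $\deg L=\sum t_k$, we have $\mu_{\max}(G_n)\le0$.

By (4), $c_1(G_n)/(nr_n)$ is arbitrarily small. Also $-\mathrm{ch}_2(G_n)/(n^2r_n)$ is arbitrarily close to
$$\tfrac18\eta^2-\tfrac16\zeta_\eta(-u)=\tfrac1{12}\zeta_\eta(2u).$$

Finally, evaluation at finitely many points of $S$ embeds $E_n$ as a subbundle of a sum of numerically trivial line bundles. So $E_n^\vee$ is a quotient of such a sum. Fix $C$ with $C\omega-\eta$ ample. Then $G_n\otimes H^{Cn}$ is globally generated for all sufficiently divisible $n$. The constant $C$ is independent of $Z$ and $\delta$, as required. ∎

The cone generated by the approximable classes is convex, and we have shown that its closure contains $\mathcal G_\omega$. By Lemma 6, every class in $\mathcal G_\omega$ is a limit of positive multiples of classes of stable bundles.

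A rational interior class is therefore a nonnegative rational combination of finitely many classes $\beta(E_i)$ with $E_i$ stable. The bundles $\mathcal End\,E_i$ are polystable with trivial determinant, and $c_2(\mathcal End\,E_i)=2\,\mathrm{rk}(E_i)\beta(E_i)$. A suitable direct sum of them realizes a multiple of the given class. Together with part (a), this proves Theorem 1(b).

## 6. Three sources of inequalities

For a positive form $\ell$, let $\mathcal C_\ell$ be the cone of finite sums $-\sum\alpha_i^2$ with $\alpha_i\in H^{1,1}(X,\mathbb R)$ and $\ell(\alpha_i)=0$. It is closed by the Hodge–Riemann relations. The first lemma is the standard Chern–Weil argument; compare [CW, PRT].

**Lemma 8.** *If $E$ is torsion-free and $\ell$-semistable, then $\beta(E)\in\mathcal C_\ell$.*

*Proof.* By (2), we may assume that $E$ is stable. Since $2\theta_u\theta_v=-(\theta_u-\theta_v)^2$, and $u,v$ can be rescaled, $\mathcal C_\ell$ contains the classes of all surfaces. The class $\beta(E)-\beta(E^{\vee\vee})$ is effective, so we may also assume that $E$ is reflexive.

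By [BS], $E$ has an admissible Hermite–Einstein metric for the flat Kähler metric defining $\ell$. Its Chern forms are integrable and represent $\beta(E)$ as a current [SW, §3]. Write the normalized trace-free curvature at a point as $\sum\alpha_a\otimes T_a$, with the $T_a$ orthonormal and Hermitian. Then $\ell(\alpha_a)=0$, and the form representing $\beta(E)$ is $-\frac12\sum\alpha_a^2\in\mathcal C_\ell$. The class of a closed current on $X$ is its average over translations. ∎

We also need that *stability of a fixed sheaf $E$ is an open condition on $\ell|_{N^1}$*. To see this, embed $E$ in $L^{\oplus m}$ for a line bundle $L$. For $F\subset E$, the class $\mathrm{rk}(F)c_1(L)-c_1(F)$ is effective, hence nef. Suppose $F$ has slope at least that of $E$ for some form in a small compact neighbourhood of $\ell|_{N^1}$. Then this nef class is bounded. So only finitely many classes $c_1(F)$ need to be tested.

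### Quaternionic inequalities

Regard $\mathbb H=\mathbb C\oplus\mathbf j\mathbb C$ as a complex vector space by right multiplication. Let $a,b:U\to\mathbb H$ be complex linear maps. The formulas
$$\ell_a(\theta_v)=|a(v)|^2,\qquad\ell_b(\theta_v)=|b(v)|^2,\qquad\pi(\theta_v)=b(v)\overline{a(v)}$$
define linear maps on $H^{1,1}(X,\mathbb R)$. This is because their right sides are quadratic in $v$ and invariant under phases.

The quadratic form $\ell_a\ell_b-|\pi|^2$ vanishes on matrices of rank one, so it is a linear combination of $2\times2$ minors. Hence there is a unique linear form $\Psi_{a,b}$ on $H^{2,2}(X,\mathbb R)$ with
$$\Psi_{a,b}(\alpha^2/2)=\ell_a(\alpha)\ell_b(\alpha)-|\pi(\alpha)|^2 .$$

**Lemma 9.** *Let $\ell$ be positive and let $E$ be torsion-free and $\ell$-semistable. Suppose that, for some $\lambda\ge0$, the form $\ell_a+\lambda\ell_b$ is a positive multiple of $\ell$ on $N^1$. Then $\Psi_{a,b}(\beta(E))\ge0$.*

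*Proof.* On $\ker(\ell_a+\lambda\ell_b)$, the quadratic form equals $-\lambda\ell_b^2-|\pi|^2\le0$. By (2), we may therefore assume that $E$ is stable.

Perturb $a,b,\lambda$ so that $\lambda>0$ and $(a,b):U\to\mathbb H^2$ is bijective. Then $\ell_a+\lambda\ell_b$ is positive, and $E$ is stable for it by openness. Apply Lemma 8 and pass to the limit. ∎

Two examples will be used. Write $v=\sum c_kv_k$.

If $a$ and $b$ take values in $\mathbb C$, then $\Psi_{a,b}(\gamma)$ is the value of the Hermitian form $\gamma$ on $a\wedge b$.

If $a=c_1+\mathbf jc_2$ and $b=c_3+\mathbf jc_4$, then $\pi(\alpha)=\alpha_{31}+\alpha_{24}+\mathbf j(\alpha_{41}-\alpha_{23})$. Hence
$$\Psi_{a,b}(\gamma)=\gamma_{13,13}+\gamma_{14,14}+\gamma_{23,23}+\gamma_{24,24}-2\,\mathrm{Re}\,\gamma_{12,34}.\tag{5}$$
In $\omega$-orthonormal bases, (5) gives Muñoz's inequality.

### Change of polarization

For a linear form $\Psi$ on $N^2$, write $Q(\alpha)=\Psi(\alpha^2/2)$ for $\alpha\in N^1$. The next lemma uses the classical induction on the rank, as in [La].

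**Lemma 10.** *Let $\ell_0,\ell_1$ be positive. Suppose that $Q(\omega)>0$ and that $Q$ is negative definite on $N^1\cap\ker\ell_i$ for $i=0,1$. If $\Psi(\beta(E))\ge0$ for all $\ell_0$-semistable torsion-free $E$, then the same holds for $\ell_1$.*

*Proof.* The form $Q$ is Lorentzian. The linear forms that are positive on $\omega$ and have negative definite kernel form a convex light cone. So $Q$ is negative definite on the kernel of each $\ell_s=(1-s)\ell_0+s\ell_1$, for $0\le s\le1$.

We prove the inequality for all $s$ by induction on the rank. Let $E$ be semistable for some $\ell_s$, and take the least such $s$. If $s=0$, we are done. Otherwise, by openness, $E$ is not $\ell_s$-stable. It is then an extension of $\ell_s$-semistable sheaves of smaller rank and equal slope. Formula (2) and the induction hypothesis finish the proof. ∎

## 7. Proof of Theorem 1(a)

Let $E$ be $\omega$-semistable and put $\beta=\beta(E)$. The cone $\mathcal G_\omega$ contains the product of any two nef classes $A,B$. Indeed, rescale them to have equal degree and use $2AB=A^2+B^2-(A-B)^2$.

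By Moonen–Zarhin [MZ, Thm. 0.1 and §2], one of the following holds.

* **(D)** $N^2=(N^1)^2$.
* **(W)** $\mathrm{End}^0(X)$ is a product of CM fields containing a Weil field $K$, and $N^2=(N^1)^2\oplus W_K$.
* **(Q)** $\mathrm{End}^0(X)$ is a definite quaternion algebra over $\mathbb Q$. Then $N^1=\mathbb R\omega$, and $N^2$ is spanned by $\omega^2$ and the planes $W_K$ of its quadratic subfields.

Using $\omega$, identify $N^1$ with the self-adjoint part of $\mathrm{End}(X)\otimes\mathbb R$ acting on $U$. Decompose this algebra into simple factors. In a suitable orthonormal basis, $N^1$ is a direct sum of blocks of the following kinds:

* the real scalars on a subspace of any dimension;
* $\mathrm{Sym}_m(\mathbb R)$ or $\mathrm{Herm}_m(\mathbb C)$ on $\mathbb C^m$, with $2\le m\le4$;
* $\mathrm{Sym}_2(\mathbb R)\otimes1$ on $\mathbb C^2\otimes\mathbb C^2$.

A dimension count leaves only two other possibilities, $\mathrm{End}(X)\otimes\mathbb R=M_2(\mathbb C)$ or $M_2(\mathbb H)$. These would require a simple surface whose endomorphism algebra is imaginary quadratic or definite quaternion, or a simple fourfold whose endomorphism algebra is a quaternion algebra over an imaginary quadratic field. No such varieties exist [Sh, §4].

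Cases 1–3 below cover (D). Case 4 is (W), and Case 5 is (Q).

### Case 1: at most one nonscalar block, of type $\mathrm{Sym}_m$ or $\mathrm{Herm}_m$

Let $U_1$ carry the nonscalar block, with $U_1=0$ if there is none. Let $U_j$, for $j\ge2$, carry the scalar blocks, with identity elements $e_j$. Put $J=\mathrm{Herm}(U_1)\oplus\bigoplus\mathbb Re_j$.

By Lemma 8, $\beta=-\sum\alpha_i^2$ with the $\alpha_i$ traceless. Average this equation over $\prod_{j\ge2}\mathrm U(U_j)$, which fixes $N^1$ and hence fixes $\beta$.

The space of Hermitian matrices is the sum of $J$, the traceless blocks on the $U_j$ with $j\geq2$, and the off-diagonal blocks. These summands have no irreducible constituents in common, so the cross terms average to zero.

For $\alpha$ traceless on $U_j$, the average of $-\alpha^2$ is a nonnegative multiple of $e_j^2$, by Schur's lemma. An off-diagonal block has the form $\alpha=\sum_l(x_ly_l^*+y_lx_l^*)$, where $(y_l)$ is an orthonormal basis of some $U_j$ with $j\ge2$. Averaging $-\alpha^2$ over the phases of the $y_l$ gives $2\sum\theta_{x_l}\theta_{y_l}$. So its full average is $Pe_j$ with $0\le P\in J$.

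Thus $\beta$ is a sum of terms $-\alpha^2$ with $\alpha\in J$ traceless, and terms $Pe_j$ with $0\le P\in J$. If $J=N^1$, we are done.

Otherwise the block is $\mathrm{Sym}_m$, and we average also over entrywise conjugation. This replaces $P$ by $\mathrm{Re}\,P\ge0$. It replaces $\alpha^2$ by $(\mathrm{Re}\,\alpha)^2+(iS)^2$, where $S$ is a real skew matrix on $U_1$. If $S=xy^T-yx^T$ with $x,y$ real, then $-(iS)^2=2\theta_x\theta_y\in\mathcal G_\omega$. This settles $m\le3$.

For $m=4$, consider the linear form $\mathrm{Re}(\gamma_{12,34}-\gamma_{13,24}+\gamma_{14,23})$. It vanishes on $(N^1)^2$ and equals $2\,\mathrm{Pf}\,S$ on $(iS)^2/2$. So the Pfaffians of the skew matrices occurring in $\beta$ sum to zero.

If $\mathrm{Pf}\,S_1>0>\mathrm{Pf}\,S_2$, rotate the pair $(S_1,S_2)$ until one Pfaffian vanishes. This preserves $(iS_1)^2+(iS_2)^2$. After finitely many such steps, all the skew matrices have rank at most two. Hence $\beta\in\mathcal G_\omega$.

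### Case 2: two nonscalar blocks

Here $U=U_1\oplus U_2$ and $N^1\subset J=\mathrm{Herm}_2\oplus\mathrm{Herm}_2$. Let $J_0\subset J$ be the traceless part. The squares of elements of $J_0$ span
$$J^2=\mathbb R\theta_1\theta_2\oplus(\mathrm{Herm}_2\otimes\mathrm{Herm}_2)\oplus\mathbb R\theta_3\theta_4 .$$
We first show that $\beta$ is a sum of classes $-\alpha^2$ with $\alpha\in J_0$. By duality, it suffices to show $\Psi(\beta)\ge0$ for each linear form $\Psi$ on $J^2$ such that $\varphi(\alpha)=-\Psi(\alpha^2/2)$ is nonnegative on $J_0$.

Identify each $U_i$ isometrically with $\mathbb H$. The map $\theta_v\mapsto(|v|^2,vi\bar v)$ identifies $\mathrm{Herm}_2$ with $\mathbb R\oplus\mathrm{Im}\,\mathbb H$. Write the elements of $J_0$ as $((x_0,x),(-x_0,y))$. Then $\varphi$ lies in the cone of semidefinite forms whose restrictions to the $x$-space and the $y$-space are multiples of $|x|^2$ and $|y|^2$.

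Any form in this cone can be written as $|L_1x+L_2y+x_0g|^2$. Here each $L_i:\mathbb R^3\to\mathbb R^s$ is conformal or zero, and $g$ and the two images span $\mathbb R^s$. Suppose $s>3$, and choose unit vectors $n_i\perp\mathrm{im}\,L_i$. Perturbing the squared norm on $\mathbb R^s$ by $\pm\varepsilon\langle n_1,\cdot\rangle\langle n_2,\cdot\rangle$ shows that the form is not extremal.

Decomposing $\varphi$ into extremal forms, we may therefore assume that the target is $\mathrm{Im}\,\mathbb H$. Each $L_i$ is then a real scalar $\lambda_i$ times a rotation. Absorb the rotations into the identifications $U_i\cong\mathbb H$, and put
$$a(q_1,q_2)=q_1+q_2,\qquad b(q_1,q_2)=gq_1+\lambda_1q_1i+\lambda_2q_2i .$$
On $J$ we have $\ell_a=\mathrm{tr}_\omega$ and $\pi=x_0g+\lambda_1x+\lambda_2y$. So the extremal form comes from $\Psi_{a,b}$, and Lemma 9 gives $\Psi_{a,b}(\beta)\ge0$. This proves the claim.

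If a block is $\mathrm{Sym}_2$, average over conjugation in that block alone. This operation preserves the determinant on the block, so it acts on $J^2$ compatibly with squares. It also fixes $\beta$. As in Case 1, it splits off terms $-(iS)^2\in\mathcal G_\omega$. Hence $\beta\in\mathcal G_\omega$.

### A reduction for Cases 3 and 4

Let $\Psi$ be a linear form on $N^2$ that is nonnegative on $\mathcal G_\omega$. We must show $\Psi(\beta)\ge0$.

The trace form $\gamma\mapsto\mathrm{tr}\,\gamma$, taken in an $\omega$-orthonormal basis, is nonnegative on $\mathcal G_\omega$. This follows from Section 5 and Bogomolov's inequality. After adding a small multiple of it to $\Psi$, we may assume:

* $Q$ is negative definite on $N^1\cap\ker\mathrm{tr}_\omega$;
* for some $\varepsilon>0$, we have $Q(\alpha)\ge\varepsilon\sum_{i<j}t_it_j$ for every nef $\alpha$ with eigenvalues $t_i$.

Then $Q$ attains a minimum on the ample classes with $t_1t_2t_3t_4=1$. Indeed, an upper bound for all the products $t_it_j$ bounds each $t_i$ above and below. Let $\eta\in N^1$ be a minimum point.

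The differential of $Q$ at $\eta$ is proportional to $\mathrm{tr}_\eta$, so $N^1\cap\ker\mathrm{tr}_\eta$ is the $Q$-orthogonal complement of $\eta$. Since $Q$ is Lorentzian and $Q(\eta)>0$, this complement is negative definite. By Lemma 10, *it suffices to prove $\Psi(\beta(E))\ge0$ for $\eta$-semistable $E$.*

### Case 3: $N^1=\mathrm{Sym}_2(\mathbb R)\otimes1$

Change basis by $\mathrm{GL}_2(\mathbb R)$ so that $\eta=1$. For $Y\in\mathrm{Sym}_2(\mathbb R)$, put $x_0=Y_{11}+Y_{22}$, $x_1=Y_{11}-Y_{22}$ and $x_2=2Y_{12}$. After a rotation,
$$Q=m_0x_0^2-m_1x_1^2-m_2x_2^2,\qquad 0\le m_1,m_2\le m_0 .$$
The upper bounds hold because $Q\ge0$ on nef classes. So $Q$ is a nonnegative combination of
$$x_0^2-x_1^2-x_2^2,\qquad x_0^2-x_1^2,\qquad 4x_0^2,\qquad x_0^2-x_2^2 .$$

Identify $U=\mathbb R^2\otimes\mathbb H=\mathbb H^2$, so that $pp^T\otimes1=\theta_p+\theta_{p\mathbf j}$ for $p\in\mathbb R^2$. Since $i+\mathbf j\,i\,\bar{\mathbf j}=0$, the first three forms come from $\Psi_{a,b}$ with $(a,b)$ equal to
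$$(q_1,\,q_2),\qquad(q_1,\,q_2i),\qquad\big(q_1+q_2i,\ (q_1+q_2i)i\big),$$
respectively. The fourth form is a rotation of the second.

In each case, $\ell_a+\ell_b$ is a positive multiple of $x_0$ on $N^1$, so Lemma 9 applies. Since $Q$ determines $\Psi$ in case (D), we are done.

### Case 4: type (W)

Every ample class is compatible with $K$. Choose an $\eta$-orthonormal eigenbasis for $\mathrm{End}^0(X)$, ordered as in Section 1. Then $N^1$ consists of the classes $\sum\alpha_k\theta_k$ with $\alpha$ constant on the parts of a certain partition of $\{1,2,3,4\}$. Also $\mathrm{tr}_\omega\alpha=\sum t_k\alpha_k$, where the $t_k$ are the eigenvalues of $\eta$ relative to $\omega$.

Extend $\Psi$ to the span of all the $\theta_i\theta_j$, invariantly under permutations within the parts. This extends $Q$ to $\mathbb R^4$ as $\sum_{i<j}\psi_{ij}\alpha_i\alpha_j$. By the reduction, $\psi_{ij}>0$ when $i$ and $j$ lie in the same part. So $Q$ is negative definite on the vectors with sum zero on each part. These vectors are $Q$-orthogonal to $N^1$.

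Consequently $Q$ is negative definite on both hyperplanes $\sum\alpha_k=0$ and $\sum t_k\alpha_k=0$. The first of them is $Q$-orthogonal to $(1,1,1,1)$. This means that the matrix $(\psi_{ij})$ has equal row sums, so $\psi_{12}=\psi_{34}$, $\psi_{13}=\psi_{24}$ and $\psi_{14}=\psi_{23}$. Thus $Q=n_1Q_1+n_2Q_2+n_3Q_3$, where
$$Q_1=(\alpha_1+\alpha_2)(\alpha_3+\alpha_4),\quad Q_2=(\alpha_1+\alpha_3)(\alpha_2+\alpha_4),\quad Q_3=(\alpha_1+\alpha_4)(\alpha_2+\alpha_3).$$
Evaluating at the permutations of $(1,1,-1,-1)$ gives $n_i>0$.

Now $Q(s,1,1,1)\ge0$ for $-1\le s\le1$. So $\sum t_k\alpha_k$ does not vanish on this segment, and hence $t_1<t_2+t_3+t_4$. By symmetry, $\eta$ satisfies (1).

Approximating $\eta$ by rational classes gives $\zeta_\eta(x)\in\mathcal G_\omega$ for $|x|=2$. Therefore
$$4(n_1+n_2+n_3)+2\,\mathrm{Re}\,(x\Psi(w))\ge0\quad\text{for all }|x|=2 .$$
That is, $\Psi(w)=z(n_1+n_2+n_3)$ with $|z|\le1$.

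So $\Psi=\sum n_i\Psi_{i,z}$, where $\Psi_{i,z}$ has quadratic form $Q_i$ and takes the value $z$ on $w$. By convexity, it suffices to treat $\Psi_{i,z}$ with $|z|=1$. By the examples after Lemma 9, these are the restrictions of $\Psi_{a,b}$ for $(a,b)$ equal to
$$(uc_1+\mathbf jc_2,\ c_3+\mathbf jc_4),\qquad(uc_1+c_3,\ c_2+c_4),\qquad(uc_1+c_4,\ c_2+c_3),$$
with a suitable phase $u$. In each case $\ell_a+\ell_b=\mathrm{tr}_\eta$ on $N^1$. Lemma 9 finishes this case.

### Case 5: type (Q)

Write $U=\mathbb C^2\otimes\mathbb C^2$, with the unit quaternions $\mathrm{SU}(2)\subset\mathrm{End}(X)\otimes\mathbb R$ acting on the first factor. Then
$$\textstyle\bigwedge^2U=(S^2\otimes\bigwedge^2)\oplus(\bigwedge^2\otimes S^2).$$
The first summand is the complexification of the rotation representation $R=\mathbb R^3$.

Each quadratic subfield $K$ determines an axis in $R$, and these axes are dense. Up to phases, $v_1v_2$ and $v_3v_4$ are the vectors $(r_1\pm ir_2)/\sqrt2$, with $r_1,r_2$ orthonormal and perpendicular to the axis. So the classes $uw+\bar u\bar w$ with $|u|=1$ are the symmetric operators on $R$ with eigenvalues $1,-1,0$ and with kernel the axis.

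It follows that $N^2$ consists of the classes $s\cdot1+B$, where $B$ is a traceless symmetric operator on $R$. The cone $\mathcal G_\omega$ contains $1+B$ whenever $B$ has eigenvalues $2,-2,0$.

Write $\beta=s\cdot1+B$. Since $\dim N^1=1$, Lemma 9 applies to all nonzero pairs $(a,b)$. Take the standard tensor basis $v_1,\dots,v_4$, and let $r=(v_1v_2+v_3v_4)/\sqrt2\in R$. Formula (5) gives
$$0\le\mathrm{tr}\,\beta-2\langle\beta r,r\rangle=4s-2\langle Br,r\rangle .$$
The pair $(a,b)=(c_1,c_4)$ gives
$$0\le\beta_{14,14}=s+\tfrac12\langle Br',r'\rangle,$$
where $r'\in R$ is a unit vector proportional to $v_1v_4-v_2v_3$.

Rotating the basis by $\mathrm{SU}(2)$, we find that all eigenvalues of $B$ lie in $[-2s,2s]$. A triple in this range with sum zero is a convex combination of permutations of $(2s,-2s,0)$. Hence $\beta\in\mathcal G_\omega$.

This completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 2

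**(i)** Here $N^1=\mathbb R\omega$ and $N^2=\mathbb R\omega^2\oplus W_K$. The pseudoeffective range follows from Proposition 3 and semidefiniteness. The range for $\mathcal G_\omega$ follows from its definition. The nef range follows by duality from
$$\zeta_\omega(x)\,\zeta_\omega(y)=(6+2\,\mathrm{Re}\,x\bar y)\,\omega^4/24.\tag{6}$$
The class $\zeta_\omega(x)$ has $k=\frac12$ and $k_m=|x|/4$. So Muñoz's inequality reads $|x|\le2$.

**(ii)** The algebraic form of the conjecture concerns classes $\eta_3,\eta_2$ in the interiors of the nef cones, such that $\alpha^2\eta_2<0$ for all $0\neq\alpha\in N^1$ with $\alpha\eta_3=0$. It predicts $\beta(E)\eta_2\ge0$ for every $\eta_3$-semistable $E$.

Take $X$ as in (i), with $\eta_3=\omega^3$ and $\eta_2=\zeta_\omega(-2)$. The hypotheses hold by (i) and because $N^1=\mathbb R\omega$. By (6), $\zeta_\omega(2)\eta_2<0$. So Theorem 1(b) gives a stable bundle $E$ with $\beta(E)\eta_2<0$.

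**(iii)** We are in case (W). Let $\Psi$ be a linear form on $N^2$, with $\Psi(\theta_i\theta_j)=\psi_{ij}$ and $\Psi(w)=y$. By Schoenberg's criterion, $\Psi$ is nonnegative on (G1) iff $\psi_{ij}=d_{ij}^2$ for four points in $\mathbb R^3$. It is then also nonnegative on (G2).

It is nonnegative on (G3) iff
$$\sum_{i<j} d_{ij}^2t_it_j\ge4|y|$$
for all positive $t$ satisfying (1) and $t_1t_2t_3t_4=1$.

If we drop condition (1), the minimum of the left side is $2(d_{12}d_{34}+d_{13}d_{24}+d_{14}d_{23})$, by the inequality of arithmetic and geometric means. For a nondegenerate tetrahedron, Case 4 shows that the minimum point satisfies (1). Degenerate tetrahedra follow by adding a small multiple of the trace form.

So the dual cone of $\mathcal G_\omega$ is given by $2|y|\le d_{12}d_{34}+d_{13}d_{24}+d_{14}d_{23}$. Dualizing again gives the stated inequalities.

**(iv)** Use the notation of Case 5, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. We have
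$$\textstyle\bigwedge^2(Y\otimes Y')=(\det Y')\,S^2Y\oplus(\det Y)\,S^2Y' .$$
Hence
$$-\tfrac12\sum_{l=1}^3(\sigma_3\otimes\sigma_l)^2=1+\mathrm{diag}(2,2,-4)\in\mathcal C_\omega\cap N^2 .$$
This class is not in $\mathcal G_\omega$, because $B$ has an eigenvalue below $-2s$.

The class $\omega^2$ is interior to $\mathcal C_\omega$, since $\mathcal C_\omega$ contains all strongly positive classes. Add a small multiple of $\omega^2$, and then take a nearby rational class in $N^2$. The result is interior to $\mathcal C_\omega$ and lies outside $\mathcal G_\omega$. Theorem 1(a) finishes the proof. ∎
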